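\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}\newcommand{\bL}{\mathbb L}\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\epsilon}\newcommand{\Mbar}{\overline M}
\newcommand{\sfb}{\mathsf b}\newcommand{\sfc}{\mathsf c}\newcommand{\sfn}{\mathsf n}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Sol}{Sol}\DeclareMathOperator{\Tot}{Tot}

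\title{The fivefold vertex is rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the all-genus equivariant Gromov--Witten series of a toric Calabi--Yau fivefold is a rational function of the exponentiated torus weights, in every non-zero curve class. This is predicted by its conjectural interpretation as a membrane index. The underlying result concerns quintuple Hodge integrals: the five-leg vertex, with arbitrary partitions on all legs and arbitrary Calabi--Yau weights, is rational in suitable bases. When each leg has degree at most one, the method returns the closed formulas conjectured by Giacchetto, Pandharipande and Schuler.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $Z$ be a Calabi--Yau fivefold and $\mathsf T$ a torus acting on $Z$ and fixing the volume form. For $\beta\neq0$ put
\[
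\mathsf F_{\mathsf T}(Z,\beta)=\sum_{g\ge0}u^{2g-2}\int_{[\Mbar_g(Z,\beta)]^{\rm vir}_{\mathsf T}}1 .
\]
Brini and Schuler \cite{BS} propose that this series computes the membrane index of Nekrasov and Okounkov \cite{NO}. An index is a localized character of $\mathsf T$, so the sum over genera should be a rational function on a cover of $\mathsf T$. This is the first assertion of Schuler's numerical form of the proposal \cite[Conj.~A]{Sch}. We prove it for all toric targets.

\begin{thm}\label{thm:main}
Let $Z$ be a smooth quasi-projective toric Calabi--Yau fivefold and let $\beta\ne0$. Let $\mathsf T$ be the four-dimensional Calabi--Yau torus of $Z$, or any subtorus of it whose fixed loci in the spaces $\Mbar_g(Z,\beta)$ are proper. Then $\mathsf F_{\mathsf T}(Z,\beta)$ is the expansion at $u=0$ of a rational function, with coefficients in $\Q$, of the exponentials $e^{u\e/2}$ of the weights $\e$ of $\mathsf T$.
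\end{thm}

\subsection{Quintuple Hodge integrals}
For $\e_1+\dots+\e_5=0$ let
\[
\mathsf H(z_1,\dots,z_n)=\sum_{g\ge0}u^{2g-2}\int_{\Mbar_{g,n}}
\frac{\prod_{i=1}^5\Lambda_g(\e_i)}{\prod_j(z_j^{-1}-\psi_j)},\qquad
\Lambda_g(\e)=\sum_k(-1)^k\lambda_k\e^{g-1-k}.
\]
Localization expresses $\mathsf F_{\mathsf T}$ through the values of $\mathsf H$ at points of the form $z_j=d/\e_i$. We deduce Theorem~\ref{thm:main} from a rationality statement for all of these values, Theorem~\ref{thm:vertex}.

Giacchetto, Pandharipande and Schuler \cite{GPS} study the case in which $d=1$ and each direction $i$ occurs at most once. They conjecture closed formulas for it. In \cite[Thm.~1.5]{GPS} they prove them when two weights are opposite and, for $n\le3$, to first order at $\e_4=\e_5=0$. The lowest case of our argument removes these restrictions. Write $[x]=2\sinh(ux/2)$ and
\[
[i]=[\e_i],\quad [ij]=[\e_i+\e_j],\quad \kappa_i=\tfrac12\coth\tfrac{u\e_i}2,\quad
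\Pi=\prod_{i=1}^5[i],\quad K=\sum_{i=1}^5\kappa_i .
\]
For $I\subset\{1,\dots,5\}$ put $V_I=\mathsf H\big((\e_i^{-1})_{i\in I}\big)/\prod_{i\in I}\mathsf H(\e_i^{-1})$.

\begin{thm}\label{thm:one}
With $\gamma(x;u)=\exp\sum_{k>0}\frac{B_{2k}B_{2k+1}(x)}{2k\,(2k+1)!}u^{2k}$, we have
\begin{gather*}
\mathsf H(\e_1^{-1})=\frac1{u^2}\prod_{i=2}^5\frac{\gamma(-\e_i/\e_1;u\e_1)}{\e_i},\qquad
V_{12}=\frac{[3][4][5]}{[12]},\qquad V_{123}=[4]^2[5]^2,\\
V_{1234}=\Pi\,[5]^2(K-\kappa_5),\qquad V_{12345}=\Pi^2\big(K^2-\tfrac14\big).
\end{gather*}
\end{thm}

By \cite[Thm.~1.3]{GPS}, this is equivalent to the $\hat{\mathsf A}$-genus formula \cite[Conj.~1.1]{GPS}.

\subsection{Earlier work}
The results we know of in higher degree all restrict the torus action. Brini and Schuler \cite{BS} treat the resolved conifold times $\C^2$ with a fiberwise action. Schuler \cite[Thm.~B]{Sch} proves his conjecture for skeletal actions that have two opposite weights at every fixed point, in curve classes avoiding those two directions. Mumford's relation then reduces each vertex to the topological vertex with at most three legs. Further special actions are treated in \cite{YZ,HS,DS}, and \cite{HS} gives numerical evidence for general ones.

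Schuler's conjecture also predicts integrality and cyclotomic denominators, and it covers non-toric targets. We prove none of these refinements. In particular, our proof inverts matrices whose determinants we do not control. We do not treat constant maps.

\subsection{The conifold point}
We study descendants of the resolved conifold times $\C^2$ as functions of the degree variable $Q$. At $Q=1$ the three Hodge classes of the conifold merge into one, of weight $\sigma=\e_1+\e_2+\e_3$. The singularity there is thus governed by $\Lambda(\sigma)\Lambda(\e_4)\Lambda(\e_5)$, which is a \emph{Calabi--Yau} triple and can be computed. This confines the amplitudes to modules of finite rank over polynomials in $Q$. In such a module, an amplitude is determined by its components involving simpler vertices, and rationality follows by induction.

A universal local theory at the conifold point also underlies recent work on the conifold gap for threefolds \cite{CGYZ,CCFZ,XY}. In \cite{XY} it is combined with the $x$--$y$ swap, as it is in our appendix. The use of $A_n$ chains to extract a vertex with more legs goes back to \cite{MOOP}, and strip geometries go back to \cite{IK}.

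\subsection*{Notation}
We use the unstable integrals $\int_{\Mbar_{0,1}}\frac1{w-\psi}=w$ and $\int_{\Mbar_{0,2}}\frac{\phi(\psi_2)}{w-\psi_1}=\phi(-w)$. We take the $\e_i$ to be complex numbers with sum zero, any four of which are algebraically independent. No information about series in $\Q(\e)((u))$ is lost in this way. Put
\[
q_i=e^{u\e_i},\qquad \K=\Q(q_1^{1/2},\dots,q_5^{1/2})\subset\bL=\C((u)),\qquad \cS(x)=\frac{\sinh(x/2)}{x/2}.
\]
The characters of the symmetric group are $\chi^\lambda_\mu$, and $c_\square$ is the content of a box.

\section{The vertex}

In this section we reduce Theorem~\ref{thm:main} to a statement about Hodge integrals. A \emph{vertex} is a five-tuple of weights with sum zero that generates the lattice $\sum\Z\e_i$. For a vertex $v=(\e_1,\dots,\e_5)$ with \emph{flags} of weights $w_1,\dots,w_n$, put
\[
\langle w_1,\dots,w_n\rangle_v=(u\e_1\cdots\e_5)^n\,\mathsf H(w_1^{-1},\dots,w_n^{-1}).
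\]
The $i$-th leg carries the Fock space $\cF_{v,i}=\bL[\mathsf y_{i,1},\mathsf y_{i,2},\dots]$, with $\deg\mathsf y_{i,d}=d$ and graded pieces $\cF^m_{v,i}$. Define
\[
W_v=\exp\sum_{n\ge1}\frac1{n!}\sum_{i_\bullet,d_\bullet}
\Big\langle\frac{\e_{i_1}}{d_1},\dots,\frac{\e_{i_n}}{d_n}\Big\rangle_v\,
\mathsf y_{i_1,d_1}\cdots\mathsf y_{i_n,d_n}.
\]
We write $W_v^I$ for the part involving only the legs in $I$.

An \emph{edge} in direction $1$, with normal degrees $k_2+\dots+k_5=-2$, joins $v$ to the vertex $v'$ with weights $-\e_1$ and $\e_i'=\e_i-k_i\e_1$. It pairs $\cF_{v,1}$ with $\cF_{v',1}$ by
\begin{equation}\label{eq:edge}
(\mathsf y_\mu,\mathsf y_\nu)=\delta_{\mu\nu}|{\rm Aut}\,\mu|\prod_j\mathsf E_{\mu_j},\qquad
\mathsf E_d=\frac{(-1)^d}{d\,d!^2\,w^4}\prod_{i=2}^5\frac{\Gamma(\e_i'/w)}{\Gamma(1+\e_i/w)},\quad w=\frac{\e_1}d .
\end{equation}
Each Gamma factor involves only one endpoint. Rescaling the variables therefore identifies the spaces $\cF_{v,1}$ for all $v$ having the same $\e_1$ and the same other weights modulo $\Z\e_1$, compatibly with all edge pairings. We use this identification throughout.

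The \emph{amplitude} of a graph is the contraction of its vertices along its edges, graded by the edge degrees. The coefficients of its logarithm are the \emph{connected amplitudes}. A \emph{$\K$-structure} on a graded $\bL$-space is the $\K$-span of a homogeneous basis. A tensor is \emph{rational} if its entries in such bases lie in $\K$. Functionals on Fock spaces are always supported in finitely many degrees.

\begin{thm}\label{thm:vertex}
There are $\K$-structures $\cK_{v,i}\subset\cF_{v,i}$ for which every vertex $W_v$ and every edge pairing is rational.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:vertex}]
The Calabi--Yau torus acts freely on the open toric orbit and transitively on every other one. Its fixed points and complete invariant curves are therefore the toric ones. By virtual localization \cite{GP}, its series $\mathsf F$ is a finite sum of connected amplitudes of the toric graph. Hence $\mathsf F\in\K$.

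Now let $\mathsf T$ be a subtorus with proper fixed loci. Localizing first to these loci shows that the coefficients of $\mathsf F$ are regular at the generic point of ${\rm Lie}\,\mathsf T$ and restrict to those of $\mathsf F_{\mathsf T}$. Write $D\mathsf F=N$ with $D\ne0$ and $N$ in $\Q[q_i^{\pm1/2}]$. Let $\partial$ be a monomial in $\partial/\partial\e_1,\dots,\partial/\partial\e_4$ of least order such that $\partial D$ is non-zero on ${\rm Lie}\,\mathsf T$. Then $\mathsf F_{\mathsf T}$ is the restriction of $\partial N/\partial D$, and the powers of $u$ cancel.
\end{proof}

\section{The conifold}

The aim of this section is to describe the descendants of $Y=\Tot_{\bP^1}\cO(-1)^{\oplus2}\times\C^2$ as functions of $Q=e^t$, first globally and then at $Q=1$.

\subsection{Descendants}
The vertices of $Y$ are $v_1=(\e_1,\dots,\e_5)$ and $v_2=(-\e_1,\e_1+\e_2,\e_1+\e_3,\e_4,\e_5)$. Put
\begin{gather*}
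(a_1,a_2,b_1,b_2)=(0,-\e_1,\e_2,\e_3),\qquad \sigma=b_1+b_2-a_1-a_2=-\e_4-\e_5,\\
A(p)=(p-a_1)(p-a_2),\qquad B(p)=(p-b_1)(p-b_2).
\end{gather*}
The equivariant cohomology $H$ has basis $1,p$ with $p|_{v_i}=a_i$. Its pairing is $\eta(f,g)=\sum_i\Res_{a_i}fg\,dp/(\e_4\e_5AB)$. The flop $\check Y$, with vertices $\check v_1,\check v_2$, is obtained by $(a,b,p,t)\mapsto(-b,-a,-p,-t)$, which preserves $\eta$. The four \emph{outer legs} have weights $b_j-a_i$. Such a leg is attached to $v_i$ in $Y$ and to $\check v_j$ in $\check Y$.

The quantum relation is $A(p\,*)=QB(p\,*)$. Hence flat sections, that is, solutions of $w\partial_ts=p*s$, correspond to solutions of the hypergeometric equation
\begin{equation}\label{eq:ode}
A(w\partial_t)f=Q\,B(w\partial_t)f
\end{equation}
through $\eta(s_f,1)=f$ and $\eta(s_f,p)=w\partial_tf$. Let $\Sol_w$ be the solution space. Here $w$ is one of $\e_4/d$, $\e_5/d$, $(b_j-a_i)/d$ with $d\ge1$. The Frobenius bases at $Q=0,\infty,1$ are
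\[
f_w^i\sim Q^{a_i/w},\qquad \check f_w^j\sim Q^{b_j/w},\qquad
f_w^\circ\sim1,\quad f_w^\bullet\sim\frac{t^{1+\sigma/w}}{\sigma+w}.
\]
Note that $s_{f^\circ_w}$ and $t^{-\sigma/w}s_{f^\bullet_w}$ form a basis of $H[[t]]$.

Let $\Omega_{g,n}$ be the Gromov--Witten classes of $Y$, summed over degrees. For $f_j\in\Sol_{w_j}$ define
\[
C(f_1,\dots,f_n)=\delta_{n,1}\frac{w_1f_1}u+\delta_{n,2}\frac{\eta(s_{f_1},s_{f_2})}{w_1+w_2}
+\sum_{2g-2+n>0}u^{2g-2+n}\int_{\Mbar_{g,n}}\frac{\Omega_{g,n}(s_{f_1},\dots,s_{f_n})}{\prod_j(w_j-\psi_j)} .
\]
By the descendant--ancestor relation \cite{KM,Giv}, $Q^{-\sum a_{i_j}/w_j}C(f^{i_1}_{w_1},\dots,f^{i_n}_{w_n})$ is the series of descendant invariants with insertions $[v_{i_j}]/(w_j-\psi_j)$, where $[v_i]$ is the class of the fixed point. By localization, it is the connected amplitude of $Y$ with additional flags of weight $w_j$ at $v_{i_j}$. We write $C^{\rm disc}$ for the sum, over set partitions of the arguments, of the products of the $C$'s.

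\subsection{The $R$-matrix}
Let $\Upsilon(z)=\exp\sum_{k>0}\frac{B_{2k}z^{2k-1}}{2k(2k-1)}$ be the Stirling series. Givental's formula \cite{Giv,Tel,Zon} states that $\Omega$ is obtained from its topological part by the unit-preserving action \cite[\S2]{PPZ} of the following $R$-matrix. It has one column $\rho(z)\in H[[z]]$ for each root $p$ of $A-QB$, characterized by three conditions:
\begin{itemize}
\item $\rho(0)$ is the normalized idempotent;
\item $e^{U/z}\rho(z)$ is flat for $w=z$, where $\partial_tU=p$;
\item at $Q=0$ we have $\rho(z)=\rho(0)\prod_\e\Upsilon(-z/\e)$, the product being over the weights of the corresponding vertex.
\end{itemize}
Put $\chi(p)=(p-a_1,p-a_2,b_1-p,b_2-p)$ and $\delta=e_3(\chi)=A'B-AB'$.

\begin{lem}\label{lem:R}
We have
$\eta(\rho(z),1)=(\e_4\e_5\delta)^{-1/2}\,r(p,z)\,\Upsilon(-z/\e_4)\Upsilon(-z/\e_5)$,
where $r\in1+z\Q[\chi,\delta^{-1}][[z]]$ is invariant under the flop. Moreover $r$ is regular at $p=\infty$, with
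\[
r(\infty,z)=\frac{\Upsilon(-z/\sigma)}{1+z/\sigma}.
\]
\end{lem}

\begin{proof}
Consider Givental's mirror integral of $\exp\big(\sum_k(x_k-\chi_k(0)\log x_k)/z\big)$ over $\{x_1x_2=Qx_3x_4\}$, against the invariant volume form. The operator $\chi_k(z\partial_t)$ inserts $x_k$, so the stationary phase expansions solve \eqref{eq:ode}. The critical points are $x_k=\chi_k(p)$. In the coordinates $x_k=\chi_ke^{y_k}$ the phase is, up to a constant, $\sum\chi_k(e^{y_k}-1-y_k)$ on $y_1+y_2=y_3+y_4$. Its Hessian is $\delta$.

Let $r$ be the expansion normalized to have constant term $1$. It lies in the stated ring and is visibly flop invariant. At $p=a_i$ we have $\chi_i=0$, and the integral splits into three Gamma integrals. This gives the condition at $Q=0$, and hence the formula.

To reach $p=\infty$, put $Q=1+\varepsilon^2$ and
\[
x_1=\ell/\varepsilon^2,\qquad x_3=-x_1(1+\varepsilon x),\qquad x_4=-x_1(1+\varepsilon y).
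\]
Up to constants, the phase and the volume form are holomorphic at $\varepsilon=0$. There they become $\ell(1+xy)-\sigma\log\ell$ and $d\ell\,dx\,dy/\ell$, and the critical point $(\sigma,0,0)$ is non-degenerate. Integrating out $x$ and $y$ leaves $\int e^{\ell/z}\ell^{-\sigma/z-2}d\ell$. The normalized expansion of $\Gamma(-\sigma/z-1)$ is the stated limit.
\end{proof}

The next statement is a form of flop invariance; compare \cite{ILLW,DS}.

\begin{prop}\label{prop:global}
The integrals of $\Omega_{g,n}$ against $\psi$-classes lie in $\C[(1-Q)^{-1}]$. Their expansions at $Q=\infty$ are the corresponding integrals for $\check Y$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:R}, Givental's graph sum is a symmetric rational function of the two roots. It is thus rational in $Q$ and the weights, and it is flop invariant. It is regular wherever the roots are finite and distinct. For any fixed $Q_0\in\bP^1\setminus\{1\}$ this holds for general weights.

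The spaces of non-constant stable maps to the resolved conifold are proper. So, on the inputs $1$ and $p$, the part of positive degree is $(\e_4\e_5)^{-1}$ times a homogeneous polynomial in the weights with coefficients in $\Q[[Q]]$. Interpolating at finitely many general weights shows that these coefficients are rational in $Q$ and regular at $Q_0$.
\end{proof}

\subsection{The conifold point}
Let $\cO=\C[[t]]((u))$. Put
\[
G_4(t)=\exp\Big(-\frac{[\e_5\partial_t]}{[\e_4\partial_t]}\log t\Big)\in t^{1+\sigma/\e_4}\big(1+\tfrac ut\,\C[[\tfrac ut]]\big),
\]
and define $G_5$ by exchanging $4$ and $5$. Then
\begin{equation}\label{eq:Gshift}
\frac{G_4(t+u\e_4/2)}{G_4(t-u\e_4/2)}=\frac{t-u\e_5/2}{t+u\e_5/2}.
\end{equation}
For partitions $\lambda,\lambda'$ set
\[
G_{\lambda\lambda'}=\frac{\prod_{\square\in\lambda}G_4(t+uc_\square\e_5)\prod_{\square'\in\lambda'}G_5(t-uc_{\square'}\e_4)}
{\prod_{\square,\square'}\big((t+uc_\square\e_5-uc_{\square'}\e_4)^2-u^2\sigma^2/4\big)} .
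\]
Let $\cG_{l,l'}$ be the $\cO$-module of collections $(X_{\mu\nu})_{\mu\vdash l,\,\nu\vdash l'}$ of the form
\[
X_{\mu\nu}=\sum_{\lambda,\lambda'}\chi^\lambda_\mu\chi^{\lambda'}_\nu\,G_{\lambda\lambda'}\,O_{\lambda\lambda'},\qquad O_{\lambda\lambda'}\in\cO .
\]
In particular $\cG_{0,0}=\cO$. Put $\sfc=(-\sigma\e_4\e_5)^{-1/2}$, and let $\sfn(w)\in\C^\times$ be the constants of Proposition~\ref{prop:triple}. We write $f^\bullet_{\mu\nu}$ for the list of solutions $\sfc\,\sfn(w)f^\bullet_w$, where $w$ runs over the $\e_4/\mu_i$ and the $\e_5/\nu_j$.

\begin{prop}\label{prop:local}
\textup{(i)} If $f_1,\dots,f_k$ are solutions regular at $t=0$, then the collection $C^{\rm disc}(f^\bullet_{\mu\nu},f_1,\dots,f_k)$ lies in $\cG_{l,l'}$.

\textup{(ii)} The genus $g$, degree $d$ invariants of $Y$ satisfy $F_{g,d}=d^{2g-3}F_{g,1}$.
\end{prop}

\begin{proof}
As $t\to0$, one root stays finite, and its column $\rho_\circ$ is regular. The other root is $p\sim\sigma/t$. On this branch we normalize $U=\sigma\log t+O(t)$. Let
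\[
\cP=\Big\{\sum_{d\ge1}\frac{t^dh_d(t)}{\sigma/d-\psi}\ :\ h_d\in\C[[t]]\Big\}.
\]

\emph{Step 1: the singular column.}
Write $f^\bullet_z=\sum_{k\ge1}g_k(z)t^{k+\sigma/z}$ with $g_1=1/(\sigma+z)$. The Frobenius recursion has the form
\[
(k-1)z(\sigma+kz)\,g_k=\sum_{l<k}P_{kl}(z)g_l,\qquad \deg P_{kl}\le2 .
\]
So $g_k=O(1/z)$ at infinity, and its non-zero poles are simple and lie at $-\sigma/d$ with $d\le k$. The leading part of \eqref{eq:ode} as $z\to\infty$ is $(1-Q)z^2\partial_t^2$, so $zg_k\to0$ for $k\ge2$.

A solution in $t^{1+\sigma/z}\C((z))[[t]]$ is determined by its first coefficient. Since $\delta\sim-\sigma^3/t^2$, Lemma~\ref{lem:R} shows that the singular column equals
\begin{equation}\label{eq:factor}
\rho_\bullet(z)\,\Upsilon(-z/\sigma)\Upsilon(-z/\e_4)\Upsilon(-z/\e_5),\qquad
\rho_\bullet(z):=\sfc\,e^{-U/z}s_{f^\bullet_z}.
\end{equation}
In particular, the coefficients of $\rho_\bullet$ in $t$ are regular at $z=0$. We also have $z\partial_tf_z^\bullet=\sum(\sigma+kz)g_kt^{k-1+\sigma/z}$, in which the pole with $d=k$ cancels. Partial fractions now give
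\begin{equation}\label{eq:pf}
\rho_\bullet(-\psi)=\varrho_0+\sum_{d\ge1}\frac{t^d\varrho_d}{\sigma/d-\psi},\qquad\varrho_d\in H[[t]].
\end{equation}
Put $\sfb(\psi)=-\psi\,\eta(\rho_\bullet(-\psi),1)$ and $\sfb_0(\psi)=-\sfc t\psi/(\sigma-\psi)$. By the above, $\sfb-\sfb_0$ lies in $\cP$ and is divisible by $t^2\psi$.

\emph{Step 2: the graph sum.}
By Mumford's formula, the scalar factor in \eqref{eq:factor} produces the class $\Theta=\prod_{\e\in\{\sigma,\e_4,\e_5\}}\e^{1-g}\Lambda_g(\e)$. We let this factor act first and the matrix $(\rho_\bullet,\rho_\circ)$ second. The stable part of $C$ becomes a sum over stable graphs with vertices coloured $\bullet$ or $\circ$. The leg and edge weights are
\[
\frac{\eta(\rho_i(-\psi),s_f)}{w-\psi},\qquad
E_{ij}(\psi,\psi')=\frac{\delta_{ij}-\eta(\rho_i(-\psi),\rho_j(-\psi'))}{\psi+\psi'}.
\]
The $\circ$-vertices are regular in $t$. With $\alpha=\sfc t/\sigma$, a $\bullet$-vertex contributes the stable part of
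\begin{equation}\label{eq:black}
\langle\phi_1,\dots,\phi_n\rangle_{\sfb}=\sum_{g,k}\frac{u^{2g-2+n}}{k!\,\alpha^{2g-2+n+k}}
\int_{\Mbar_{g,n+k}}\Theta\prod_{j\le n}\phi_j(\psi_j)\prod_{j>n}\big(\alpha\psi_j+\sfb(\psi_j)\big).
\end{equation}
Givental's formula has $-\sfb'(0)$ in place of $\alpha$; the dilaton equation allows the change. The sum over $k$ converges $t$-adically. By Taylor's formula, we may replace $\sfb$ by $\sfb_0$ if we sum over additional insertions of $(\sfb-\sfb_0)/u$.

\emph{Step 3: edges and regular legs.}
The symplectic condition reads $\eta(\rho_\bullet(\psi'),\rho_j(-\psi'))=\delta_{\bullet j}$. Together with \eqref{eq:pf} it gives
\[
E_{\bullet j}(\psi,\psi')=-\sum_d\frac{t^d}{\sigma/d-\psi}\cdot\frac{\eta(\varrho_d,\rho_j(-\psi'))}{\sigma/d+\psi'} .
\]
For $j=\circ$ the second factor lies in $\C[[t,\psi']]$. For $j=\bullet$ it has no pole at $\psi'=-\sigma/d$, because $E_{\bullet\bullet}$ is symmetric. It therefore lies in $\cP$.

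Now let $f\in\Sol_w$ be regular. The function $e^{-U/w}\eta(\rho_\bullet(-w),s_f)$ pairs flat sections for $-w$ and $w$, so it is constant. It lies in $t^{-\sigma/w}\C[[t]]$ and $\sigma/w\notin\Z$, so it vanishes. Hence the leg weight of $f$ at a $\bullet$-vertex has no pole at $\psi=w$ and lies in $\cP$.

\emph{Step 4: singular legs.}
The leg weight of $\sfc f^\bullet_w$ at a vertex of colour $j$ equals
\[
e^{U/w}\Big(\frac{\delta_{\bullet j}}{w-\psi}+E_{\bullet j}(-w,\psi)\Big).
\]
The second summand is what results from attaching the leg to an unstable $\bullet$-vertex of type $(0,2)$, followed by an edge. So we may attach all singular legs to $\bullet$-vertices, with weight $e^{U/w}/(w-\psi)$, provided those vertices are allowed to be unstable.

This rule also yields the unstable terms of $C$ that involve a singular leg. Indeed, the $(0,1)$ term of \eqref{eq:black} is $\sfb(-w)/u=w\,\eta(\rho_\bullet(w),1)/u$. A $(0,2)$ term of $C$ is $e^{U/w_1}$ times the weight of the second leg at $\psi=-w_1$.

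\emph{Step 5: conclusion.}
The product of the units $(e^Ut^{-\sigma})^{1/w}$ over the singular legs depends only on $(l,l')$. Every other insertion at a $\bullet$-vertex lies in $\cP$. By Proposition~\ref{prop:triple} with $l=l'=0$, a $\bullet$-vertex with at least one insertion and no singular leg is regular in each genus.

Fix the part of the graph away from the vertices carrying singular legs, and sum over those vertices. The result is a disconnected correlator \eqref{eq:black} for $\sfb_0$, restricted to set partitions in which every block has a singular leg. By inclusion--exclusion it is an $\cO$-combination of unrestricted disconnected correlators, with coefficients independent of $(\mu,\nu)$. These lie in $\cG_{l,l'}$ by Proposition~\ref{prop:triple}. All sums converge $t$-adically in each order of $u$, and (i) follows.

For $g\ge2$, the same argument shows that the only singular term of $\int\Omega_{g,0}$ is the $\bullet$-vertex without insertions, a multiple of $t^{2-2g}$. The polar part of $\sum_dd^{2g-3}Q^d$ is a non-zero multiple of $t^{2-2g}$. By Proposition~\ref{prop:global} this proves (ii) for $g\ge2$. For $g=0,1$ argue in the same way with $\Omega_{0,3}(p,p,p)$ and $\int\Omega_{1,1}(p)$, which have at most simple poles by \eqref{eq:black}.
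\end{proof}

\section{Admissible families}

In this section we isolate the properties just proved and show that few functions have them.

\begin{defn}
A \emph{family} $\Phi$ of type $(m,m')$ and degree $\le k$ assigns to each $\mu\vdash m$, $\nu\vdash m'$ a multilinear form $\Phi_{\mu\nu}$ on $\prod_i\Sol_{\e_4/\mu_i}\times\prod_j\Sol_{\e_5/\nu_j}$, symmetric in arguments with the same $w$. The form must be the contraction of the $s_f$ with a tensor that is a Laurent series in $u$. Each coefficient of this series must have entries in $\C[Q,(1-Q)^{-1}]$ that are $O(Q^k)$ at infinity.

The family is \emph{admissible} if $\Phi(f^\bullet_{\mu\nu},f_1,\dots,f_r)$ lies in $\cG_{l,l'}$ for all $l,l'$ and all regular solutions $f_1,\dots,f_r$ of total type $(m-l,m'-l')$.
\end{defn}

Admissible families of a given type form an $\bL[Q]$-module. Evaluating on the $f^i_w$ and removing the factors $Q^{a_i/w}$ embeds it in $\cE[[Q]]$, where
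\[
\cE=\bigoplus_{m_1+m_2=m,\ m_1'+m_2'=m'}\cF^{m_1}_{v_1,4}\otimes\cF^{m_2}_{v_2,4}\otimes\cF^{m_1'}_{v_1,5}\otimes\cF^{m_2'}_{v_2,5}.
\]
Put $N=\dim\cE$. We call the summands \emph{components}. For $m'=0$, a component is \emph{mixed} if $m_1,m_2>0$.

Apply functionals of total degree $\le k$ to the outer legs in the amplitude of $Y$, and divide by the closed amplitude. We call the part of degree $(m,m')$ on the legs $4$ and $5$ a \emph{geometric family}. It is admissible of degree $\le k$. Indeed, for $w=(b_j-a_i)/d$ the series $f^i_w$ terminates after $d$ steps. It is therefore regular at $Q=1$, and Propositions~\ref{prop:global} and~\ref{prop:local} apply. Furthermore, for $w=\e_2/d$ we have
\begin{equation}\label{eq:outer}
f^1_w=\prod_{k=1}^d\frac{\e_3-(k-1)w}{\e_1+kw}\;\check f^1_w ,
\end{equation}
and similarly for the other outer legs. This constant is exactly the factor by which $\mathsf E_d$ changes when an edge along that leg is attached to $\check v_1$ instead of $v_1$. So if graphs are attached to the outer legs in total degree $k$, the expansion at $Q=\infty$ is $Q^k$ times the amplitude of $\check Y$ with the same graphs attached.

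\subsection{Finite rank}

\begin{lem}\label{lem:rank}
\begin{enumerate}
\item[(i)] The module of admissible families of type $(m,m')$ has rank at most $N$.
\item[(ii)] If $\Phi_{\mu\nu}$ vanishes on one tuple of non-zero solutions, then $\Phi_{\mu\nu}=0$.
\item[(iii)] An admissible family of type $(m,0)$ with $m\ge2$ vanishes if its mixed components do.
\item[(iv)] Let $\mathsf S$ be the shift $t\mapsto t+u\e_4$. There is a non-zero $P\in\K[Q]$ such that $P\,\mathsf S$ preserves admissible families of type $(m,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The character table is invertible. Hence the leading coefficient in $u$ of an admissible tensor has a pole at $Q=1$ whose order is bounded in terms of the type. For degree $\le k$, these leading coefficients span a $\C$-space of dimension at most $Nk+O(1)$. By $u$-adic approximation, the families of degree $\le k$ have $\bL$-dimension at most $Nk+O(1)$. This excludes rank $N+1$.

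(ii) No $(b_j-a_i)/w$ is an integer, so the monodromy of $\Sol_w$ is irreducible \cite{BH}. The three local monodromies have infinite order in ${\rm PGL}_2$. The projective monodromy group is thus neither finite nor dihedral, so it is Zariski dense. The eigenvalue ratios $e^{\pm2\pi i\e_1/w}$ at $Q=0$ distinguish the different $w$. By Goursat's lemma \cite[\S1.8]{Kat}, the monodromy is dense in $\prod_w{\rm PGL}(\Sol_w)$. Hence $\bigotimes_w{\rm Sym}^{k_w}\Sol_w$ is irreducible. The kernel of $\Phi_{\mu\nu}$ is a subrepresentation of it.

(iii) By (ii), $\Phi_\mu=0$ whenever $\mu$ has at least two parts. Let $X$ be the value of $\Phi_{(m)}$ on the singular solution. By orthogonality of characters, $X$ lies in both $G_{(m)\emptyset}\cO$ and $G_{(1^m)\emptyset}\cO$. Suppose $X\ne0$. Comparing homogeneous parts in $(t,u)$ shows that $R=G_{(m)\emptyset}/G_{(1^m)\emptyset}$ is a rational function of $t/u$. At $u=1$, \eqref{eq:Gshift} gives
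\[
\frac{R(t+\e_4/2)}{R(t-\e_4/2)}=\frac{t^2-\e_5^2/4}{t^2-(m-\frac12)^2\e_5^2}.
\]
The divisor of the left side has degree zero on each coset of $\Z\e_4$. For $m\ge2$ this fails for the right side. So $X=0$, and (ii) applies.

(iv) Since $w\partial_ts_f=p*s_f$, the shift of a family is a family. By \eqref{eq:Gshift}, $\mathsf SG_{\lambda\emptyset}/G_{\lambda\emptyset}$ is a rational function. Its denominators are of the form $t-ux$ with $e^{ux}\in\K$, and $(Q-e^{ux})/(t-ux)\in\cO$.
\end{proof}

\begin{lem}\label{lem:descent}
Let ${\rm pr}$ be a projection to a set of components that is injective on admissible families, and fix $\K$-structures on those components. Let $\Phi_0,\dots,\Phi_N$ be admissible with rational projections, and let $\Phi_1,\dots,\Phi_N$ be independent over $\bL[Q]$. Then $\Phi_0$ is a $\K(Q)$-linear combination of $\Phi_1,\dots,\Phi_N$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:rank}(i) there is a relation $\sum P_i\Phi_i=0$ over $\bL[Q]$ with $P_0\neq0$. Project it, and apply a $\K$-linear map $\bL\to\K$ that does not kill $P_0$. This gives a relation over $\K[Q]$ among the projections. It lifts because ${\rm pr}$ is injective.
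\end{proof}

\subsection{The lowest types}
Let $w=\e_4$. We say that a family of type $(1,0)$ has \emph{exponents} $(i_1,i_2;j_1,j_2)$ if, for $r=1,2$, we have $\Phi(f^r_w)=O(Q^{a_r/w+i_r})$ at $0$ and $\Phi(\check f^r_w)=O(Q^{b_r/w+j_r})$ at $\infty$. The next lemma is a variant of Riemann's characterization of the hypergeometric function.

\begin{lem}\label{lem:riemann}
Let $\Phi$ be admissible with exponents satisfying $i_1+i_2=j_1+j_2$. Put $\tilde a_r=a_r+i_rw$ and $\tilde b_r=b_r+j_rw$. Then
\[
\Phi(f^1_w)={\rm const}\cdot Q^{\tilde a_1/w}\sum_{d\ge0}Q^d\prod_{k=0}^{d-1}
\frac{[\tilde b_1-\tilde a_1-kw]\,[\tilde b_2-\tilde a_1-kw]}{[(k+1)w]\,[\tilde a_1-\tilde a_2+(k+1)w]},
\]
and the constant, an element of $\bL$, determines $\Phi$.
\end{lem}

\begin{proof}
We first show that an admissible family with $i_1+i_2>j_1+j_2$ is zero. Let $\phi$ be its leading coefficient in $u$, and let $f,g$ be a basis of $\Sol_w$. The quotient of Wronskians ${\rm Wr}(\phi(f),\phi(g))/{\rm Wr}(f,g)$ lies in $\C[Q,(1-Q)^{-1}]$. It is regular at $Q=1$, because $\phi(f^\circ_w)\in\C[[t]]$ and $\phi(f^\bullet_w)\in t^{1+\sigma/w}\C[[t]]$. It is $O(Q^{i_1+i_2})$ at $0$ and $O(Q^{j_1+j_2})$ at $\infty$, so it vanishes. Thus $\phi$ kills a non-zero solution, and $\phi=0$ by Lemma~\ref{lem:rank}(ii).

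Now let $\theta=w\partial_t$ and $\mathsf D=[\theta-\tilde a_1][\theta-\tilde a_2]-Q[\theta-\tilde b_1][\theta-\tilde b_2]$. This operator is a combination of $\mathsf S$, $1$ and $\mathsf S^{-1}$. Since $\sum\tilde b_r-\sum\tilde a_r=\sigma$, the coefficient of $\mathsf S^{\pm1}$ vanishes at $t=\pm u\sigma/2$. By \eqref{eq:Gshift}, that is the pole of $\mathsf S^{\pm1}G_4/G_4$. So $\mathsf D\Phi$ is admissible. Its exponents are $(i_1+1,i_2+1;j_1,j_2)$, hence $\mathsf D\Phi=0$. Solving this recursion gives the formula, and Lemma~\ref{lem:rank}(ii) gives the last claim.
\end{proof}

\begin{lem}\label{lem:two}
The admissible families of type $(1,1)$ and degree $\le0$ are spanned by $C(f)C(g)$ and $C(f,g)$.
\end{lem}

\begin{proof}
Write the leading coefficient of such a family in the bases $s_{f^\circ_w}$, $t^{-\sigma/w}s_{f^\bullet_w}$. By admissibility, all four entries are regular and the two off-diagonal entries vanish at $t=0$. The tensor is therefore constant in $Q$ and lies in a space of dimension two. The two given families are independent at $Q=0$.
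\end{proof}

\section{Degree one}

In this section we prove Theorem~\ref{thm:one}. Let $F_d=\sum_gu^{2g-2}F_{g,d}$, and let $V'_I$ denote $V_I$ at $v_2$. Consider the connected amplitude of $Y$ with degree-one flags on the legs $I$ of $v_1$ and $I'$ of $v_2$. Divide it by the one-point functions of these flags. If $I'=\emptyset$, its constant term is $V_I$. If both sets are non-empty, its constant term is zero. Its coefficient of $Q$ is $F_1V_{1I}V'_{1I'}$.

\subsection{One and two markings}
Lemma~\ref{lem:riemann}, applied to $C(f)$ with exponents $(0,0;0,0)$, gives
\[
\varphi\,V_{14}=\frac{[2][3][5]}{[14]},\qquad \varphi:=[4][5]F_1=1+O(u^2).
\]
By this identity, $\varphi$ is symmetric in $\{1,4\}$ and in $\{2,3,5\}$. By its definition, $\varphi$ is symmetric in $\{4,5\}$ and invariant under the substitution $\iota\colon v_1\mapsto v_2$. Hence it is invariant under $S_5$ and $\iota$.

Composing two conjugates of $\iota$ gives each shift $(\e_i,\e_j)\mapsto(\e_i+\e_1,\e_j-\e_1)$ with $i,j\ne1$. A rational function invariant under these shifts depends only on $\e_1$. By symmetry, the coefficients of $\varphi$ are constant, and homogeneity forces $\varphi=1$. This proves the formula for $V_{12}$. With Proposition~\ref{prop:local}(ii) it also gives
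\begin{equation}\label{eq:closed}
F_d=\frac1{d\,[d\e_4][d\e_5]} .
\end{equation}

Let $h$ be the ratio of the two sides of the formula for $\mathsf H(\e_1^{-1})$. We have $F_1=\langle\e_1\rangle_{v_1}\mathsf E_1\langle-\e_1\rangle_{v_2}$. The identities $\gamma(-x;u)\gamma(x+1;u)=1$ and $\gamma(x;u)\gamma(-x;u)=1/\cS(ux)$ turn $\varphi=1$ into $h\cdot(h\circ\iota)=1$. Since $h$ is symmetric in $\e_2,\dots,\e_5$, it is invariant under the shifts above. It is therefore a series in $(u\e_1)^2$. Then $h^2=1$, and so $h=1$.

\subsection{Three and four markings}
For $J\subset\{2,3\}$ let $\Phi_J$ be the connected family of type $(1,0)$ with normalized flags on the legs $J$ of $v_1$. It is a polynomial in geometric families, hence admissible. By connectedness in $Y$ and $\check Y$, the exponents of $\Phi_2$ are $(0,1;1,0)$ and those of $\Phi_{23}$ are $(0,1;1,1)$. Lemma~\ref{lem:riemann} gives $F_1V_{124}/V_{24}=[24][3]/([4][1])$, that is, $V_{124}=[3]^2[5]^2$.

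The family $\Phi_{23}/V_{234}-\Phi_2/V_{24}$ has exponents $(1,1;1,1)$, so it is a multiple of $Q\Phi_\emptyset$. Its normalized coefficients of $Q$ at $v_1$ and at $v_2$ are therefore equal:
\[
\frac{V_{1234}}{V_{234}}=\frac{V_{124}}{V_{24}}+V_{14}'\Big(\frac{V_{123}}{V_{234}}-\frac{V_{12}}{V_{24}}\Big).
\]
Using $[\e_i\pm\e_j]=[i][j](\kappa_j\pm\kappa_i)$, the two summands on the right equal $\Pi(\kappa_2+\kappa_4)/[1]^2$ and $\Pi(\kappa_1+\kappa_3)/[1]^2$. The formula for $V_{1234}$ follows.

\subsection{Five markings}
Now let $\Phi_J$ be the corresponding connected family of type $(1,1)$. Both $\Phi_2$ and $\Phi_{23}$ have degree $\le1$, the latter because its outer flags sit at different vertices of $\check Y$. The difference $\Phi_{23}/V_{2345}-\Phi_2/V_{245}$ vanishes at $Q=0$, so Lemma~\ref{lem:two} applies to it after division by $Q$.

Place the flags $(4,5)$ at $(v_1,v_1)$, $(v_1,v_2)$ and $(v_2,v_2)$ in turn. We find that the vectors
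\[
\big(V_{1J45},\ V_{1J4}V'_{15},\ V_{1J}V'_{145}\big)/V_{J45},\qquad J=\{2\},\{2,3\},
\]
agree modulo $(1,1,1)$ and $(V_{45},0,V_{45}')$. Put $M=[2][3]$ and $M'=[12][13]$. Then $V_{45}/V'_{45}=-M/M'$, $V'_{145}=M'^2$ and $V'_{15}=M'[4]/[\e_5-\e_1]$. Hence
\[
\frac1{V_{J45}}\Big(V_{1J45}+MM'V_{1J}-\frac{(M+M')[4]}{[\e_5-\e_1]}V_{1J4}\Big)
\]
is the same for both $J$. For $J=\{2\}$ it equals $(\Pi(K+\kappa_1)-S)/[1]^2$, where $S=(M+M')[4][5]^2/[\e_5-\e_1]$. Therefore
\[
V_{12345}=\Pi^2(K^2-\kappa_1^2)+S\Pi(\kappa_1-\kappa_5)-MM'[4]^2[5]^2 .
\]
The last two terms add up to $M^2[4]^2[5]^2=\Pi^2/[1]^2$. Since $\kappa_1^2-[1]^{-2}=\frac14$, this proves Theorem~\ref{thm:one}.\qed

\section{All degrees}

In this section we prove Theorem~\ref{thm:vertex}. Strips provide several candidate $\K$-structures on each leg. The vertex with three legs shows that they coincide, and five legs are then reduced to three.

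\subsection{Strips and two legs}
Fix weights $c_2,\dots,c_5$ with sum zero. A \emph{letter} $j\in\{2,\dots,5\}$ is a vertex with a right leg of some weight $\tau$, a left leg of weight $c_j-\tau$, and three more legs of weights $c_i$, $i\ne j$. A \emph{word} is a chain of letters, each right leg being glued to the next left leg. For $i\neq j$, the word $ij$ is a copy of $Y$ whose left and right legs are outer legs. Its flop is $ji$. The \emph{charge} of a letter is the degree of its right leg minus that of its left leg.

Admissible families of type $(0,0)$ are polynomials in $Q$. So \eqref{eq:outer} yields the following rule. \emph{A connected amplitude of a word does not change when two different adjacent letters are exchanged together with their charges, unless the curve class is supported on the edge between them.} Here an amplitude with a negative edge degree is zero.

The \emph{left state} of the word $i^k$ is its amplitude with the last right leg left open, divided by its part of degree zero on that leg. We weight the $r$-th letter by $x_r^{\rm charge}$. The \emph{right state} of $j^l$ is defined symmetrically, with weights $y_r^{-\rm charge}$.

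\begin{lem}\label{lem:strip}
For each $\tau$ there are series $|\pi\rangle$ and $\langle\pi'|$ in variables $\pi_d,\pi'_d$ of degree $d$, whose coefficients are homogeneous bases of the Fock spaces at the two ends of an edge of weight $\tau$, with
\begin{equation}\label{eq:cauchy}
\langle\pi'|\pi\rangle=\exp\sum_d\frac{\pi_d\pi'_d}{d\,[dc_2][dc_3][dc_4][dc_5]} .
\end{equation}
For all $i,j,k,l$, the left state of $i^k$ is obtained by setting $\pi_d=[dc_i]\sum x_r^d$, and the right state of $j^l$ by setting $\pi'_d=[dc_j]\sum y_r^d$.
\end{lem}

\begin{proof}
Let $i\ne j$. The logarithm of the pairing of the two states is the sum of the connected amplitudes of $i^kj^l$ with middle degree $n>0$. Move all letters $j$ to the left. At the end the middle degree is $-n$. So the amplitude vanishes unless, at some step, the class is supported on the edge being flopped. This happens exactly when one letter $i$ has charge $n$, one letter $j$ has charge $-n$, and all other charges vanish. In that case the amplitude is given by \eqref{eq:closed}. Hence the pairing is \eqref{eq:cauchy} with the stated substitutions.

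For $k,l\ge n$, the degree $n$ part of this kernel has rank equal to the number of partitions of $n$. So the coefficients of either state span the Fock space in degree $n$. Fix $j$. It follows that all left states with $i\ne j$ are specializations of a single series $|\pi\rangle$, whose coefficients form a basis. Varying $j$ removes the restriction on $i$. The same argument applies to right states.
\end{proof}

Regard $v=(\e_1,\dots,\e_5)$ as the letter $2$, with $\tau=\e_1$ and $c=(\e_1+\e_2,\e_3,\e_4,\e_5)$. Let $\cK^2_{v,1}\subset\cF_{v,1}$ be the $\K$-span of the coefficients of $|\pi\rangle$. Define $\cK^j_{v,i}$ for all $i\neq j$ by permuting the indices.

Appending a letter $j$ with $x=1$ to the word $j^k$, for large $k$, shows that this letter acts by
\begin{equation}\label{eq:letter}
|\pi_d\rangle\longmapsto\exp\Big(\sum_d\frac{[dc_j]\,\pi_d}{d\prod_i[dc_i]}\Big)\;\big|\pi_d+[dc_j]\big\rangle .
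\end{equation}
The exponential is an invertible series over $\K$, and the translation of $\pi$ is unitriangular. Together with Lemma~\ref{lem:strip} this gives the following.
\begin{enumerate}
\item[(S1)] $W_v^{ij}$ is rational for $\cK^j_{v,i}\otimes\cK^i_{v,j}$. For every $n$, its contractions with rational functionals on leg $j$, truncated to degrees $\le n$, fill out $\cK^j_{v,i}$ in degrees $\le n$.
\item[(S2)] On the edge of $Y$, $\cK^2_{v_1,1}$ is dual to $\cK^3_{v_2,1}$, and $\cK^3_{v_1,1}$ is dual to $\cK^2_{v_2,1}$.
\item[(S3)] If $v'$ is obtained from $v$ by $(\e_i,\e_j)\mapsto(\e_i+\e_1,\e_j-\e_1)$, then $\cK^i_{v,1}=\cK^j_{v',1}$.
\end{enumerate}

\subsection{Three legs}

\begin{prop}\label{prop:three}
For all $v$, $k$ and $m$ there is a $\K$-structure $\cT^m_{v,k}$ on $\cF^m_{v,k}$ with the following property. For all distinct $i,j\ne k$, the part of $W_v^{ijk}$ of degree $m$ on leg $k$ is rational for $\cK^j_{v,i}\otimes\cK^i_{v,j}\otimes\cT^m_{v,k}$.
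\end{prop}

\begin{proof}
We use induction on $m$, for all vertices and legs at once. We may take $v=v_1$ and $k=4$. The case $m=0$ is (S1).

\emph{The case $m=1$.}
Place the letter $j\in\{2,3\}$ between $|\pi\rangle$ and $\langle\pi'|$. Let $\Xi^j(\pi,\pi')$ be its amplitude with one extra flag of weight $\e_4$, divided by its amplitude without that flag. Write $\Xi^2=\sum\xi_{\lambda\mu}\pi_\lambda\pi'_\mu$. We claim that $\xi_{\lambda\mu}\in\K\,\xi_{\emptyset\emptyset}$. Since $\xi_{\emptyset\emptyset}=\langle\e_4\rangle_v$ does not depend on the choice of the legs $1,2$, the claim proves the case $m=1$.

Form the same ratio for the word $23$, with variable $Q$ on its edge. The coefficient of $\pi_\lambda\pi'_\mu$ is an admissible family of type $(1,0)$. By \eqref{eq:letter}, its two components are the coefficients of $\pi_\lambda\pi'_\mu$ in
\[
\Xi^2\big(\pi_d,\ Q^d(\pi'_d+[dc_3])\big)\qquad\text{and}\qquad
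\Xi^3\big(Q^d(\pi_d+[dc_2]),\ \pi'_d\big).
\]
They vanish to orders at least $|\mu|$ and $|\lambda|$. The expansion at infinity is $Q^{|\lambda|+|\mu|}$ times the analogous expression for the word $32$ in $Q^{-1}$. So the exponents are $(|\mu|,|\lambda|;|\lambda|,|\mu|)$.

By Lemma~\ref{lem:riemann}, the first component lies in $\xi_{\lambda\mu}\K[[Q]]$. Its coefficient of $Q^{|\mu|+n}$ is a non-zero $\K$-multiple of $\xi_{\lambda,\mu\cup(n)}$, plus a $\K$-combination of those $\xi_{\lambda\nu}$ for which $\nu$ has the same size as $\mu\cup(n)$ and more parts. Induction on the size, and downward induction on the number of parts, give $\xi_{\lambda\mu}\in\K\xi_{\lambda\emptyset}$. Exchanging left and right gives $\xi_{\lambda\emptyset}\in\K\xi_{\emptyset\emptyset}$.

\emph{The case $m\ge2$.}
A \emph{test family} is a geometric family of type $(m,0)$ obtained by applying functionals that are rational for the structures $\cK^1$. We apply them either to leg $2$ of $v_1$ and leg $3$ of $v_2$, or to leg $3$ of $v_1$ and leg $2$ of $v_2$. The other two outer legs are left empty. By the induction hypothesis, (S2) and \eqref{eq:closed}, the mixed components of test families are rational.

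At $Q=0$ a test family is a product of contractions of two-leg vertices. By (S1), these values span $\cE$ over $\bL$. Choose $N$ test families with independent values at $Q=0$, and let $\Psi\in{\rm GL}_N(\bL[[Q]])$ have them as its columns. Apply Lemma~\ref{lem:descent} to the mixed components, using Lemma~\ref{lem:rank}(iii) and (iv). We find that every test family is a $\K(Q)$-combination of the columns of $\Psi$, and that
\begin{equation}\label{eq:qde}
E\,\Psi(q_4Q)=\Psi(Q)\,M(Q),\qquad M\in{\rm Mat}_N(\K(Q)).
\end{equation}
Here $E$ acts on the component $(m_1,m_2)$ by $q_1^{-m_2}$.

By \eqref{eq:qde}, $M$ is regular at $Q=0$ and $M(0)$ is conjugate to $E$. The rows of $\Psi(0)$ in the component $(m,0)$ form a basis of the left $1$-eigenspace of $M(0)$. That space is defined over $\K$, so we can choose a basis of $\cF^m_{v,4}$ that makes these rows rational. Let $\cT^m_{v,4}$ be its $\K$-span.

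For a row $\sum\psi_nQ^n$ of $\Psi$ in this component, \eqref{eq:qde} expresses $\psi_n(q_4^n-M(0))$ over $\K$ in terms of $\psi_0,\dots,\psi_{n-1}$. The matrix $q_4^n-M(0)$ is invertible for $n\ge1$. So these rows are rational, and hence so is the $(m,0)$ component of every test family.

For the first kind of test family, this component is the contraction of $W^{124}_{v_1}$ with $W^{13}_{v_2}$ along the edge. By (S1) and (S2), the second factor supplies all rational functionals on leg $1$ in each degree. This proves the claim for $\{i,j\}=\{1,2\}$. The second kind proves it for $\{1,3\}$, with the same structure $\cT^m_{v,4}$.

Finally, each pair $\{i,j\}$ determines its structure uniquely, because by (S1) the contractions of $W_v^{ij4}$ span $\cF^m_{v,4}$. We have shown that pairs sharing an index give the same structure. Hence all pairs do.
\end{proof}

The tensor $W_v^{14}$ is a part of both $W_v^{124}$ and $W_v^{134}$. Its contractions with $\cT$-rational functionals on leg $4$ therefore lie in both $\cK^2_{v,1}$ and $\cK^3_{v,1}$. By (S1) they span each graded piece of $\cF_{v,1}$ over $\bL$. So $\cK^2_{v,1}=\cK^3_{v,1}$. By symmetry,
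\[
\cK_{v,i}:=\cK^j_{v,i}
\]
is independent of $j$. Contracting leg $1$ instead, (S1) gives $\bigoplus_m\cT^m_{v,4}=\cK_{v,4}$. Thus all vertices with three legs are rational for the structures $\cK$.

By (S3), $\cK_{v,1}$ does not change when the other weights of $v$ are shifted by multiples of $\e_1$. Such a shift turns any edge into the edge of $Y$. By (S2), all edge pairings are rational.

\subsection{Five legs}
Fix a type $(m,m')$. Test families of type $(m,0)$ involve only three-leg vertices, so all their components are rational. The same holds for their analogues of type $(0,m')$. Products of the two are admissible of type $(m,m')$, and their values at $Q=0$ span $\cE$. We thus have $N$ independent admissible families that are entirely rational.

Let $\Phi$ be the geometric family of type $(m,m')$ obtained by applying rational functionals to the legs $2$ and $3$ of $v_1$. Consider the component in which all flags in directions $4$ and $5$ lie at $v_2$. It is a contraction of $W_{v_1}^{123}$ with $W_{v_2}^{145}$, divided by the closed amplitude, so it is rational. By Lemma~\ref{lem:rank}(ii), the projection to this component is injective. Lemma~\ref{lem:descent} then shows that every component of $\Phi$ is rational.

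Now take the components with $m_2'=0$, for all $m$ and $m'$. They show that the contraction of the full vertex $W_{v_1}$ with $W^{14}_{v_2}$ along the edge is rational. By (S1), $W^{14}_{v_2}$ supplies all rational functionals on leg $1$ in each degree. Hence $W_{v_1}$ is rational, and Theorem~\ref{thm:vertex} is proved.\qed

\appendix
\section{Triple Hodge integrals from topological recursion}

In this appendix we evaluate the correlators \eqref{eq:black} for $\sfb_0$, including their unstable terms.

\begin{prop}\label{prop:triple}
There are constants $\sfn(w)\in\C^\times$ such that, for all $\phi_1,\dots,\phi_k\in\cP$, the collection
\[
\prod_j\sfn(w_j)\,t^{\sigma/w_j}\cdot\Big\langle\frac1{w_1-\psi},\frac1{w_2-\psi},\dots,\phi_1,\dots,\phi_k\Big\rangle^{\rm disc}_{\sfb_0}
\]
lies in $\cG_{l,l'}$. Here $w_j$ runs over the $\e_4/\mu_i$ and $\e_5/\nu_i$, with $\mu\vdash l$ and $\nu\vdash l'$.
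\end{prop}

\subsection{The spectral curve}
Let $\omega_{g,n}$ be the differentials of topological recursion for the curve $\bP^1$, with $y$ the affine coordinate and
\[
x=\e_4\log(t-y)+\e_5\log y,\qquad dx=\frac{\sigma(y-y_*)}{y(t-y)}\,dy,\qquad y_*=-\frac{\e_5t}\sigma .
\]
Write $x-x(y_*)=-\zeta^2/2$, and put $y_1=dy/d\zeta|_{\zeta=0}$ and $\xi=y_1/(y-y_*)$. One computes $y_1=\pm\e_4\e_5\alpha$. We use two results.

The first is the formula of Eynard \cite{Eyn,DOSS}. Let $R^{-1}(\psi)$ and $1-T(\psi)/\psi$ be the saddle point expansions of $\int e^{x/\psi}\xi\,dx$ and $\int e^{x/\psi}dy$, normalized to start with $1$. Let $RT1$ be the result of translating the trivial theory by $T$ and then acting by $R$. Then
\[
\omega_{g,n}=(\pm y_1)^{2-2g-n}\sum_{k_1,\dots,k_n}\int_{\Mbar_{g,n}}(RT1)_{g,n}\prod_j\psi_j^{k_j}\,d(\partial_x^{k_j}\xi)(y_j),
\]
where the sign depends only on conventions. For our curve both integrals are Beta integrals, and they give
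\[
R^{-1}(\psi)=\Upsilon(\psi/\e_4)\Upsilon(\psi/\e_5)\Upsilon(\psi/\sigma),\qquad
1-\frac{T(\psi)}\psi=\frac{R^{-1}(\psi)}{1-\psi/\sigma}.
\]
So $RT1$ is $\Theta$ translated by $-\psi^2/(\sigma-\psi)=\psi+\sfb_0/\alpha$. This is the class in \eqref{eq:black}. We put $\hbar=u\e_4\e_5$, so that $\hbar/y_1=\pm u/\alpha$.

The second is the $x$--$y$ swap formula of \cite[Prop.~3.1]{ABDKS}, which proves a conjecture of Hock. As $y$ is an affine coordinate, it applies to ordinary topological recursion. Put
\[
\hat x=\frac{\e_4}{\cS(u\e_5\partial_y)}\log(t-y)+\frac{\e_5}{\cS(u\e_4\partial_y)}\log y,\qquad y_j^\pm=y_j\pm\frac{\hbar z_j}2 .
\]
For $(g,n)\neq(0,1)$, the differential $(-1)^n\omega_{g,n}$ is the coefficient of $\hbar^{2g-2+n}$ in
\[
\prod_j\Big(\sum_{r\ge0}\big(d_j\tfrac1{dx_j}\big)^r\operatorname{Coeff}_{z_j^r}\,e^{-z_j(\cS(\hbar z_j\partial_{y_j})\hat x_j-x_j)}\Big)
(-1)^{n-1}\sum_{n\text{-cycles }\tau}\ \prod_j\frac{dy_j}{y_j^+-y_{\tau(j)}^-}.
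\]

\subsection{Residues}
For $w=\e_4/d$, $\e_5/d$ and $\sigma/d$, the function $e^{-x/w}$ is meromorphic at $y=t$, $0$ and $\infty$ respectively. We take residues at these points. Integration by parts turns the operator $d\frac1{dx}$ into $1/w$. Define $\sfn(w)$ by
\[
\sfn(w)\,t^{\sigma/w}=\pm\Res e^{-x/w}\xi\,dx,
\]
where the sign absorbs the signs above. Up to a non-zero constant, $\sfn(w)$ is a binomial coefficient with irrational upper entry, so it does not vanish.

Put $z_j=1/w_j$ and $\phi_w=\exp\big(-w^{-1}\cS(\hbar\partial_y/w)\hat x\big)$. Comparing the two formulas gives
\begin{equation}\label{eq:det}
\prod_j\sfn(w_j)t^{\sigma/w_j}\Big\langle\frac1{w_1-\psi},\dots,\frac1{w_n-\psi}\Big\rangle^{\rm disc}_{\sfb_0}
=\Res_{y_1}\cdots\Res_{y_n}\ \det\Big(\frac1{y_i^+-y_j^-}\Big)\prod_j\phi_{w_j}(y_j)\,dy_j ,
\end{equation}
where the integrand is first expanded in $u$.

The unstable terms in \eqref{eq:det} need a separate check. For $(0,2)$, use the identity $\big(d_1\frac1{dx_1}+d_2\frac1{dx_2}\big)\omega_{0,2}=d\xi\otimes d\xi$. For $(0,1)$, compute the ratio of the $(1,1)$ term to the $(0,1)$ term. On both sides it is the non-zero quantity
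\[
-\frac{u^2}{24t^2}\,z\sigma(1+z\sigma)\big(\e_4^2+\e_5^2+z\sigma\e_4\e_5\big).
\]

The following is a residue form of the Frobenius character formula.

\begin{lem}\label{lem:frob}
Let $\mu\vdash m$ and $y_j^\pm=y_j\pm\mu_jh/2$, and let $g$ be a power series. Expanding in $h$ first, we have
\[
\Res_{y_1=0}\cdots\Res_{y_n=0}\det\Big(\frac1{y_i^+-y_j^-}\Big)\prod_j\prod_{k=1}^{\mu_j}\frac{g(y_j^-+(k-\frac12)h)}{y_j^-+(k-\frac12)h}\,dy_j
=\sum_{\lambda\vdash m}\chi^\lambda_\mu\frac{\dim\lambda}{m!\,h^m}\prod_{\square\in\lambda}g(c_\square h).
\]
\end{lem}

\begin{proof}
By Cauchy's formula, the determinant is $\prod_j(\mu_jh)^{-1}$ times the product over $i<j$ of the cross-ratios
\[
\frac{(y_i^+-y_j^+)(y_i^--y_j^-)}{(y_i^+-y_j^-)(y_i^--y_j^+)}.
\]
A cross-ratio is multiplicative under subdivision of either interval. So the factors involving $y_1$ can be absorbed into $g$, and the inner residues are known by induction on $n$.

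Rescale to $h=1$, and consider the term of the inner sum indexed by $\lambda$. Put $d=\mu_1$, $l_i=\lambda_i+L-i$ with $L$ large, and $s=y_1^-+L-\frac12$. The remaining integrand is
\[
\frac1d\prod_{i=1}^L\frac{s+d-l_i}{s-l_i}\prod_{k=1}^d\frac{g(s-L+k)}{s+k}\,ds,
\]
and we must sum its residues at all finite poles. Those at $s=-k$ cancel against the numerator. Let $\Delta(l)=\prod_{i<j}(l_i-l_j)/\prod_il_i!=\dim\lambda/|\lambda|!$. The residue at $s=l_i$ is $\Delta(l+de_i)/\Delta(l)$ times $\prod_kg(\lambda_i-i+k)$. Since $\Delta$ is antisymmetric, the sum over $i$ adds ribbons of size $d$ with their usual signs. The Murnaghan--Nakayama rule completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triple}]
By linearity and $t$-adic continuity, we may take each $\phi_i$ to be of the form $t^d/(\sigma/d-\psi)$. Then \eqref{eq:det} applies. From the definitions,
\[
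\phi_{\e_4}(y)=\frac{G_4(y)}{t-y},\qquad\phi_{\e_5}(y)=\frac{G_5(t-y)}y,\qquad
\phi_{\e_4/d}(y)=\prod_{k=1}^d\phi_{\e_4}\big(y^-+(k-\tfrac12)u\e_5\big),
\]
and similarly for $\phi_{\e_5/d}$.

Apply Lemma~\ref{lem:frob} at $y=t$ with $h=u\e_5$, and then at $y=0$ with $h=u\e_4$. Each time, absorb the cross-ratios with the other variables into $g$. We obtain a sum over $\lambda,\lambda'$ of $\chi^\lambda_\mu\chi^{\lambda'}_\nu$ times a term independent of $\mu$ and $\nu$.

Up to a constant in $\bL$, that term is a product of three factors. The first is the numerator of $G_{\lambda\lambda'}$. The second is the product of the cross-ratios between the boxes of $\lambda$ and those of $\lambda'$. It is a polynomial divided by the denominator of $G_{\lambda\lambda'}$. The third is the iterated residue at infinity. In each order of $u$, its integrand has a Laurent expansion whose coefficients are polynomials in $t$, so this factor lies in $\cO$. Hence the term lies in $G_{\lambda\lambda'}\cO$.
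\end{proof}

\end{document}
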